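\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\hL}{\widehat{\mathcal L}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\Apl}{A_{PL}}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\Sing}{\operatorname{S}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CDGA}{\operatorname{CDGA}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\id}{\mathrm{id}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
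\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Formality of the little $N$-disks operad from Arnold's forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary proof that the little $N$-disks operad is formal over the
rational numbers, both as an operad of chain complexes and in the sense of
commutative differential graded algebras. The proof works for every $N\geq1$,
includes the operation of arity zero, and also gives the formality of the
inclusion of little $m$-disks in little $N$-disks for $N\geq m+2$. It uses
Arnold's logarithmic forms, a partition of unity, and families of disks whose
radii tend to zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper contains a short proof of the formality of the little $N$-disks
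operad $\cB_N$. The theorem is due to Kontsevich \cite{Kon}, and to Tamarkin
\cite{Tam} for $N=2$. Lambrechts and Voli\'c \cite{LV} carried out Kontsevich's
argument in detail and extended it to commutative differential graded algebras
(CDGAs), to the operation of arity $0$, and to the inclusions
$\cB_m\to\cB_N$. We recover all of their formality theorems. Throughout,
$\cB_N(0)$ is a point, and $\Sing_*$ denotes singular chains.

\begin{thm}\label{T:stable}
For every $N\geq1$ the operad $\cB_N$ is stably formal over $\BQ$. That is,
$\Sing_*(\cB_N;\BQ)$ and $\Ho_*(\cB_N;\BQ)$ are connected by quasi-isomorphisms
of operads of chain complexes.
\end{thm}

The second theorem takes the product of cochains into account. We use the notion
of a CDGA model of an operad from \cite[Definition 3.1]{LV}, which is recalled in
Section~\ref{sec:models}.

\begin{thm}\label{T:unstable}
For every $N\geq1$ the operad $\cB_N$ is formal over $\BQ$. That is, the cooperad
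of algebras $\Ho^*(\cB_N;\BQ)$ is a CDGA model for it.
\end{thm}

A linear isometry $\BR^m\to\BR^N$ induces a morphism $\cB_m\to\cB_N$, by acting
on the centers of the disks and leaving the radii unchanged.

\begin{thm}\label{T:relative}
If $m\geq1$ and $N\geq m+2$, then $\cB_m\to\cB_N$ is both stably formal and
formal over $\BQ$.
\end{thm}

Extension of scalars gives the same statements over $\BR$. They contain
\cite[Theorems 1.1, 1.2 and 1.4]{LV}, where the unstable results exclude
dimension $2$ and the relative result assumes $N\geq2m+1$. These improvements
are known. Formality over $\BQ$ and the range $N\geq m+2$ were obtained in
\cite{FW} and \cite{TW}, and \cite{TW} shows that the range is sharp. Our
contribution is the proof.

We know of three earlier methods that apply in higher dimensions. The method of
\cite{Kon,LV} needs Fulton--MacPherson compactifications, semi-algebraic fiber
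integrals and a complex of graphs. Fresse and Willwacher \cite{FW} use
obstruction theory and computations in graph complexes. Boavida de Brito and
Horel \cite{BH} use an additivity theorem and completions to transport the
action of the Grothendieck--Teichm\"uller group from $\cB_2$ to $\cB_N$; they
then rely on the surjectivity of the cyclotomic character, as Petersen \cite{Pet}
did for $N=2$. For $N=2$ there are also proofs by mixed Hodge theory \cite{CH}
and by logarithmic geometry \cite{Vai,DPP}. None of these tools appears below,
and the planar case is proved along with the others. We quote only the classical
descriptions of the cohomology of arrangement complements and configuration
spaces, the de Rham theorem, and the existence of cofibrant replacements.

We now describe the argument. Arnold \cite{Arn} observed that the forms
$d\log(z_j-z_i)$ generate a copy of the cohomology of the configuration space of
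$\BC$ inside its de Rham complex. Two things prevent this from being a proof of
the theorems.

The first is that the observation concerns only the plane. Write a point of
$\BR^3$ as $(z,t)\in\BC\oplus\BR$. Two distinct points differ in $z$ or in $t$.
Choose a function $y_{ij}$ of the direction from the $i$th point to the $j$th
that is $0$ near $z_i=z_j$ and $1$ near $t_i=t_j$. Then
\[
\sign(t_j-t_i)\;dy_{ij}\wedge d\log(z_j-z_i)
\]
is a smooth closed form, and it represents a generator of $\Ho^2(S^2;\BC)$. In
any dimension, expressions of this kind lead to a \v Cech--de Rham model $\cL$ of
the configuration spaces. Counting logarithmic factors gives $\cL$ a second
grading, the \emph{weight}. On cohomology the weight equals the degree, and this
forces formality.

The second is that Arnold's forms do not respect the composition of disks.
Insert disks with centers $z_i'$ into a disk with center $z_a$ and radius $r_a$.
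The new differences of centers are
\[
r_a(z'_j-z'_i)\qquad\text{and}\qquad
(z_j-z_a)\Big(1-\frac{r_a}{z_j-z_a}\,z'_i\Big).
\]
The factor $r_a$ in the first expression is dealt with by adjoining variables for
the logarithms of the radii. The last factor in the second is close to $1$ when
the disks are small. We therefore use families of disks, depending on a parameter
$\lambda\to\infty$, in which this error decays exponentially while the forms grow
at most polynomially. Modulo exponentially small terms the forms are then
\emph{exactly} compatible with composition. This proves formality over a large
ring $\Lambda$ of functions of $\lambda$. Finally, formality amounts to the
existence of a certain derivation. That is a linear condition, so it descends
from $\Lambda$ to $\BQ$.

Several of these ideas have a history. The closest earlier work is \cite{BH},
where the plan of splitting off a plane and drawing the weights from it already
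appears. The use of Arnold's forms for the operad $\cB_2$ follows a suggestion of
Beilinson, carried out in \cite{Vai,DPP}; our families play the role of the
tangential basepoints of \cite{DPP}. Dividing moderate functions by negligible
ones is Colombeau's device \cite{Col}. The principle that purity implies
formality goes back to \cite{DGMS,Sul}; see the survey \cite{EH}. Criteria for
formality in terms of the Euler derivation are found in \cite{Man,MR} and are
related to Kaledin's class \cite{Kal}. Descent theorems for operads, under
various hypotheses, are in \cite{GNPR,Roi,Emp}. We prove the versions of these
statements that we need.

\subsection{Plan of the paper}
\begin{itemize}
\item Section~\ref{sec:models} fixes notation and reduces unstable formality to
the formality of a diagram of CDGAs.
\item Section~\ref{sec:weights} shows that a pure weight grading, over any
nonzero commutative $\BQ$-algebra, implies formality over $\BQ$.
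\item Section~\ref{sec:L} constructs the cooperad $\cL$ and proves that it is
pure.
\item Section~\ref{sec:P} compares $\cL$ with the little disks operad.
\item Section~\ref{sec:proofs} deduces the three theorems.
\end{itemize}

\section{Notation, operads, and CDGA models}\label{sec:models}

Tensor products are over $\BQ$, and CDGAs are non-negatively graded. We write
$\Apl$ for rational polynomial forms, $\Omega(U)$ for the smooth complex-valued
forms on a manifold $U$, and $\Conf_A(U)$ for the space of injections of a finite
set $A$ into $U$.

\subsection{Little disks}
Operads are indexed by finite sets. To discuss a partial composition $\circ_a$
we always use the notation
\begin{equation}\label{eq:setting}
a\in A,\qquad A''=(A\setminus\{a\})\amalg A',\qquad q\colon A''\to A,
\end{equation}
where $q$ sends $A'$ to $a$ and fixes the other elements. The set $A'$ may be
empty.

For a Euclidean space $V$ of dimension $N\geq1$, a point of $\cB_V(A)$ is a
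family $(p_i,r_i)_{i\in A}$ with $p_i\in V$, $r_i>0$, $|p_i|+r_i\leq1$, and
$r_i+r_j\leq|p_j-p_i|$ for $i\neq j$. In the composite $(p,r)\circ_a(p',r')$ the
disk labeled $i\in A'$ is $(p_a+r_ap'_i,\,r_ar'_i)$, and the disks labeled by
$A\setminus\{a\}$ are unchanged. Thus $\cB_N=\cB_{\BR^N}$, and the morphism of
Theorem~\ref{T:relative} is the inclusion $\cB_W\subset\cB_V$ given by a subspace
$W\subset V$.

\subsection{CDGA models}
Following \cite[Section 3]{LV}, a cooperad of CDGAs is a \emph{CDGA model} for a
topological operad $\cO$ if one can find the following data:
\begin{itemize}
\item a strong symmetric monoidal functor $u$ from some symmetric monoidal
category to spaces, and an operad $\cO'$ in that category with $u(\cO')$ weakly
equivalent to $\cO$;
\item a contravariant symmetric monoidal functor $\Phi$ to CDGAs, connected to
$\Apl\circ u$ by monoidal natural quasi-isomorphisms (such functors have K\"unneth
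maps $\Phi(X)\otimes\Phi(Y)\to\Phi(X\times Y)$ and take the unit object to the
ground field);
\item a cooperad $\cA'$ weakly equivalent to the given one, and equivariant
quasi-isomorphisms $\cA'(n)\to\Phi(\cO'(n))$ that respect the counit and, through
the K\"unneth maps, the cocompositions.
\end{itemize}
For a morphism of operads one asks for the same data with $\cO'$ and $\cA'$
replaced by morphisms. \emph{Formal} means that the cohomology is a model.
A morphism is \emph{stably formal} if its singular chains are connected to its
homology by quasi-isomorphisms of morphisms of operads.

Let $\cT$ be the free category with finite products containing an operad, or, in
the relative case, a morphism of operads. Its objects are the formal finite
products of components. An operad (or morphism) $\cO$ in a category with finite
products is the same thing as a product-preserving functor $X\mapsto\cO(X)$ on
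$\cT$. In particular a cooperad of CDGAs gives a contravariant functor on $\cT$
that turns products into tensor products.

\begin{lemma}\label{L:diagram}
Let $\cB$ be $\cB_V$ or $\cB_W\subset\cB_V$. If the functors
$X\mapsto\Apl(\cB(X))$ and $X\mapsto\Ho^*(\cB(X);\BQ)$ from $\cT^{op}$ to $\CDGA$
are connected by natural quasi-isomorphisms, then $\cB$ is formal over $\BQ$.
\end{lemma}

\begin{proof}
Every functor $\Phi\colon\cT^{op}\to\CDGA$ has the K\"unneth maps
$\alpha\otimes\beta\mapsto\mathrm{pr}_1^*\alpha\cdot\mathrm{pr}_2^*\beta$, and
every natural transformation respects them. To arrange that $\Phi(1)=\BQ$ along
the zig-zag, replace $\Phi(X)$ by its subalgebra $\BQ$ whenever there is a
morphism $1\to X$. This defines a subfunctor, naturally in $\Phi$. It is
quasi-isomorphic to $\Phi$, since such an $X$ is a product of components of arity
one, so that $\cB(X)$ is contractible. Now take $u=\cB(-)$,
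$\Phi=\Ho^*(\cB(-);\BQ)$ and $\cA'=\Ho^*(\cB;\BQ)$, with the identity maps.
\end{proof}

\section{Weights and descent}\label{sec:weights}

This section is purely algebraic. To treat all three theorems at once, we call a
\emph{dg object} any one of the following: a functor $\cT^{op}\to\CDGA$, an operad
of chain complexes, or a morphism of such operads. Homological degree $n$ is
counted as degree $-n$. In each case a dg object is a family of cochain complexes
with multilinear operations of degree $0$. It is \emph{formal} if it is connected
to its cohomology by quasi-isomorphisms.

Over $\BQ$, the dg objects of each kind form a model category whose weak
equivalences are the quasi-isomorphisms and whose fibrations are the surjections.
See \cite[Section 4]{BG} for CDGAs, \cite[Section 2]{Hin} for algebras over
colored operads (which include operads with arity $0$), and
\cite[Theorem 11.6.1]{Hir} for diagrams. We use only the following consequence.
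Every $\cA$ receives a quasi-isomorphism from a cofibrant object $\cM$. A morphism
out of $\cM$ lifts through any surjective quasi-isomorphism. It also lifts through
an arbitrary quasi-isomorphism up to homotopy, and homotopic morphisms agree in
cohomology.

\begin{defin}
A \emph{weight grading} on a dg object is a decomposition into subcomplexes
$\cA=\bigoplus_{w\in\BZ}\cA_w$ for which the operations add weights. It is
\emph{pure} if $\Ho^n(\cA_w)=0$ whenever $n\neq w$. A dg object with such a
grading is called pure.
\end{defin}

\begin{lemma}\label{L:pure}
A pure dg object over a commutative $\BQ$-algebra is formal over that algebra.
\end{lemma}

\begin{proof}
Let $\tau\cA_w\subset\cA_w$ be spanned by the elements of degree $<w$ and the
cocycles of degree $w$. Then $\tau\cA=\bigoplus_w\tau\cA_w$ is closed under the
operations. Sending the former elements to $0$ and the latter to their classes
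defines a morphism $\tau\cA\to\Ho(\cA)$. By purity, this morphism and the
inclusion $\tau\cA\to\cA$ are quasi-isomorphisms.
\end{proof}

\begin{prop}\label{P:descent}
Let $\cA$ be a dg object over $\BQ$ and let $\Lambda$ be a nonzero commutative
$\BQ$-algebra. If $\cA\otimes\Lambda$ is connected by $\Lambda$-linear
quasi-isomorphisms to a pure dg object, then $\cA$ is formal over $\BQ$.
\end{prop}

\begin{proof}
Let $\cM\to\cA$ be a cofibrant replacement and put $\cM_\Lambda=\cM\otimes\Lambda$.
We first construct a derivation $\delta$ of $\cM$, of degree $0$ and commuting with
$d$, that acts on $\Ho^n(\cM)$ as multiplication by $n$.

By Lemma~\ref{L:pure}, $\cA\otimes\Lambda$ is connected over $\Lambda$ to an object
$\cH$ with zero differential. Carry the morphism $\cM\to\cA\otimes\Lambda$ along this
zig-zag, by composing or lifting. The result extends to a $\Lambda$-linear
quasi-isomorphism $f\colon\cM_\Lambda\to\cH$, which is surjective because $\cH$ has
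zero differential. Multiplication by the degree is a derivation $E$ of $\cH$. Let
$\varepsilon$ have degree $0$ and square $0$. Then
\[
\id+\varepsilon f\colon\ \cM_\Lambda\oplus\varepsilon\cM_\Lambda\longrightarrow
\cM_\Lambda\oplus\varepsilon\cH
\]
is a surjective quasi-isomorphism of dg objects, where $\cM_\Lambda$ acts on $\cH$
through $f$. The morphism $x\mapsto x+\varepsilon Ef(x)$ from $\cM$ to its target
therefore lifts to a morphism $x\mapsto x+\varepsilon\delta'(x)$. This says that
$\delta'\colon\cM\to\cM_\Lambda$ is a derivation commuting with $d$ and that
$f\delta'=Ef$. Hence $\delta'(x)$ is cohomologous to $nx$ for every cocycle $x$ of
degree $n$. Choose a $\BQ$-linear map $\pi\colon\Lambda\to\BQ$ with $\pi(1)=1$. Then
$\delta=(\id\otimes\pi)\delta'$ has the required properties.

Now let $s$ and $t$ have degree $0$, with $dt=0$, and consider the dg object
\[
\cM^\sharp=\BQ[t,t^{-1}]\otimes\BQ[s,ds]\otimes\cM
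\quad\text{with differential}\quad d+ds\cdot(t\partial_t-\delta).
\]
Here $d$ is the usual differential of the tensor product. The new differential is
a derivation, and it has square zero because $(ds)^2=0$ and $d\delta=\delta d$. The
power of $t$ is a weight grading. Up to a shift, $\cM^\sharp_w$ is the mapping cone
of the endomorphism $\partial_s+w-\delta$ of $\BQ[s]\otimes\cM$. On
$\BQ[s]\otimes\Ho^n(\cM)$ this endomorphism is $\partial_s+w-n$. It is bijective for
$n\neq w$, and for $n=w$ it is surjective with kernel $\Ho^w(\cM)$. Thus
$\cM^\sharp$ is pure, and the morphism $\cM^\sharp\to\cM$ given by $t=1$, $s=ds=0$ is
a quasi-isomorphism. Lemma~\ref{L:pure} finishes the proof.
\end{proof}

\section{The cooperad of logarithmic forms}\label{sec:L}

In this section we build a pure model of the configuration spaces of $V$ and make
it a cooperad. Fix an orthogonal decomposition
\[
V=\bigoplus_{c\in C}V_c
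\]
in which each $V_c$ is identified with $\BR$ or $\BC$. We call $c$ \emph{real} or
\emph{complex} accordingly, and write $v^c$ for the components of $v\in V$. Fix
also positive integers $w_c$, one for each complex $c$, such that
\begin{equation}\label{eq:weights}
\sum_{c\text{ complex}}w_c=N-1 .
\end{equation}
For $N=1$ this sum is empty.

\subsection{Logarithmic forms}
For a finite set $A$, let $O^c(A)$ be the graded commutative $\BQ$-algebra with
generators $\theta_{ij}=\theta^c_{ij}$ of degree $\dim_\BR V_c-1$, for $i\neq j$ in
$A$, and with relations
\begin{equation}\label{eq:relations}
\begin{aligned}
&\theta_{ji}=\theta_{ij}, &&
\theta_{ij}\theta_{jk}+\theta_{jk}\theta_{ki}+\theta_{ki}\theta_{ij}=0
&&(c\text{ complex}),\\
&\theta_{ji}=-\theta_{ij},\quad\theta_{ij}^2=1,\quad &&
\theta_{ij}\theta_{jk}+\theta_{jk}\theta_{ki}+\theta_{ki}\theta_{ij}=-1\quad
&&(c\text{ real}).
\end{aligned}
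\end{equation}
We realize $\theta^c_{ij}$ as the closed form $d\log(p^c_j-p^c_i)$ or as the locally
constant function $\sign(p^c_j-p^c_i)$, respectively.

This embeds $O^c(A)\otimes\BC$ in $\Omega(\Conf_A(V_c))$. Moreover, for any set $G$ of
pairs, the subalgebra generated by the $\theta^c_{ij}$ with $\{i,j\}\in G$ maps
isomorphically onto the complex cohomology of
\[
\{p\in V_c^A: p_i\neq p_j\text{ for all }\{i,j\}\in G\}.
\]
For complex $c$ these are the theorems of Arnold \cite{Arn} and Brieskorn
\cite[Lemme 5]{Bri}. For real $c$ they are elementary: the relations define the
algebra of functions on the linear orders of $A$, and the components of the
displayed space are convex and are distinguished by the signs.

Put $O(A)=\bigotimes_cO^c(A)$, with zero differential.

\subsection{The CDGA $\cL(A)$}
Let $\Delta$ be the simplex with vertex set $C$ and barycentric coordinates $y^c$.
Let $\Pi$ be the product of copies of $\Delta$ indexed by the two-element subsets of
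$A$, with coordinates $y^c_{ij}=y^c_{ji}$. A face $F$ of $\Pi$ is a family of
non-empty subsets $F_{ij}\subset C$. We write $\Apl(F)$ for the polynomial forms on
$F$, that is, the tensor product of the algebras $\Apl(F_{ij})$. Set
\[
U_F=\{p\in V^A: p^c_i\neq p^c_j\text{ whenever }c\in F_{ij}\}\subset\Conf_A(V),
\]
and let $O_F\subset O(A)$ be the subalgebra generated by the $\theta^c_{ij}$ with
$c\in F_{ij}$. The open sets $U_F$ are dense and shrink as $F$ grows, so each
$\Omega(U_F)$ is a subalgebra of $\Omega(U_\Pi)$. By the previous subsection and the
K\"unneth formula,
\begin{equation}\label{eq:local}
O_F\otimes\BC\longrightarrow\Omega(U_F)\quad\text{is a quasi-isomorphism.}
\end{equation}

Suppose that a complex $R$ is equipped with subcomplexes $R_F$ that increase with
$F$. Define
\[
\Gamma(R)=\{\beta\in\Apl(\Pi)\otimes R:\
\beta|_F\in\Apl(F)\otimes R_F\text{ for every face }F\}.
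\]
We write $\Gamma(O)$ and $\Gamma(\Omega)$ for the cases $R_F=O_F$ and
$R_F=\Omega(U_F)$.

\begin{defin}
The CDGA of \emph{logarithmic forms} is $\cL(A)=\cL_V(A):=\Gamma(O)$. For complex $c$
we give $\theta^c_{ij}$ weight $w_c$. The other $\theta^c_{ij}$ and the elements of
$\Apl(\Pi)$ have weight $0$.
\end{defin}

The relations \eqref{eq:relations} and the subalgebras $O_F$ are homogeneous, so this
is a weight grading. Only finitely many weights occur in each $\cL(A)$.

\begin{lemma}\label{L:Gamma}\
\begin{enumerate}
\item[(i)] A chain map $R\to R'$ that restricts to quasi-isomorphisms $R_F\to R'_F$
for all $F$ induces a quasi-isomorphism $\Gamma(R)\to\Gamma(R')$.
\item[(ii)] The algebra $\cL(A)$ is generated by the subalgebras $\cL(\{i,j\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Polynomial forms on a subcomplex of $\Delta$ extend to $\Delta$
\cite[Section 10]{FHT}. So for each face $f$ of $\Delta$ we can choose a graded
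subspace $E_f\subset\Apl(\Delta)$ that vanishes on the faces not containing $f$ and
restricts isomorphically onto $\Apl(f,\partial f)$, the forms on $f$ vanishing on
its boundary. Induction on skeleta shows that
$\bigoplus_{f'\subset f}E_{f'}\to\Apl(f)$ is bijective.

Put $E_F=\bigotimes E_{F_{ij}}$. Restriction to $F$ kills $E_{F'}$ for
$F'\not\subset F$ and maps $\bigoplus_{F'\subset F}E_{F'}$ bijectively to $\Apl(F)$.
It follows that
\[
\Gamma(R)=\bigoplus_FE_F\otimes R_F .
\]
Both $E_F$ and $O_F$ are spanned by products having one factor for each pair
$\{i,j\}$, which gives (ii). For (i), filter $\Gamma(R)$ by the subcomplexes of
elements that vanish on all faces of dimension $<k$. The filtration is finite, and its
quotients are the complexes $\bigoplus_{\dim F=k}\Apl(F,\partial F)\otimes R_F$.
\end{proof}

\subsection{Comparison with the configuration space}
Choose a smooth function $\chi\geq0$ on $[0,1]$ that vanishes near $0$ and is positive
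on $[N^{-1/2},1]$. Define $\varphi\colon\Conf_A(V)\to\Pi$ by
\[
\varphi^c_{ij}(p)=\frac{\chi(|v^c|/|v|)}{\sum_{b\in C}\chi(|v^b|/|v|)},
\qquad v=p_j-p_i .
\]
For $p\in\Conf_A(V)$ let $F(p)$ be the largest face $F$ with $p\in U_F$, so that
$F(p)_{ij}=\{c:p^c_i\neq p^c_j\}$. Since $\chi$ vanishes near $0$,
\begin{equation}\label{eq:near}
\varphi\text{ maps a neighborhood of $p$ into }F(p).
\end{equation}
For $\beta\in\Gamma(\Omega)$, let $\psi(\beta)$ be the form obtained by substituting
$y=\varphi(p)$. It is initially defined on $U_\Pi$. By \eqref{eq:near}, near any $p$ it
is computed from $\beta|_{F(p)}$, whose coefficients are smooth near $p$. So it extends
smoothly to $\Conf_A(V)$.

\begin{prop}\label{P:psi}
The CDGA map $\psi\colon\cL(A)\otimes\BC\to\Omega(\Conf_A(V))$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
The map $\cL(A)\otimes\BC\to\Gamma(\Omega)$ is a quasi-isomorphism by \eqref{eq:local}
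and Lemma~\ref{L:Gamma}(i). The rest is the usual \v Cech--de Rham argument. Let
$\iota\colon\Omega(\Conf_A(V))\to\Gamma(\Omega)$ send $\alpha$ to $1\otimes\alpha$. Then
$\psi\iota=\id$. Pull back along
\[
(t,y,p)\longmapsto\big((1-t)y+t\varphi(p),\,p\big)
\]
and integrate over $t\in[0,1]$. This preserves polynomial dependence on $y$, so it
defines a chain homotopy $h$ between $\id$ and $\iota\psi$ on
$\Apl(\Pi)\otimes\Omega(U_\Pi)$.

It remains to see that $h$ preserves $\Gamma(\Omega)$. If $p\in U_F$ then
$F\subset F(p)$. By \eqref{eq:near} and the convexity of $F(p)$, the form $h(\beta)|_F$ is
computed near $p$ from $\beta|_{F(p)}$. Its coefficients are therefore smooth near $p$.
\end{proof}

\begin{prop}\label{P:purity}
The weight grading of $\cL(A)$ is pure.
\end{prop}

\begin{proof}
The algebra $\Ho^*(\Conf_A(V);\BC)$ is generated by classes pulled back from the spaces
$\Conf_{\{i,j\}}(V)$. This is due to Arnold and Cohen \cite{Arn,Coh} for $N\geq2$ and is
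clear for $N=1$. The map $\psi$ is compatible with these pullbacks, so by
Proposition~\ref{P:psi} we may assume that $A=\{1,2\}$.

Then $O(A)$ has the basis $\theta^J=\prod_{c\in J}\theta^c_{12}$, for $J\subset C$, and
\[
\cL(A)=\bigoplus_{J\subset C}\Apl(\Delta,Y_J)\,\theta^J,\qquad
Y_J=\bigcup_{c\in J}\{y^c=0\}\subset\Delta .
\]
The summand $J=\emptyset$ contributes one class, of degree and weight $0$. If
$\emptyset\neq J\neq C$, then $Y_J$ is a cone on any vertex outside $J$, and the summand
is acyclic. For $J=C$ we have $Y_J=\partial\Delta$, and we get one class of degree
\[
|C|-1+\sum_c(\dim_\BR V_c-1)=N-1 .
\]
Its weight is $N-1$ by \eqref{eq:weights}.
\end{proof}

\subsection{The cooperad structure}\label{sec:coop}
To record the radii of the disks, put
\[
\hL(A)=\cL(A)\otimes\BQ[\ell_i,d\ell_i:i\in A],\qquad\deg\ell_i=0 .
\]
With the notation \eqref{eq:setting}, we define the cocomposition
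$\hL(A'')\to\hL(A)\otimes\hL(A')$ by the following substitutions. Primes mark the
generators of the second factor.
\begin{equation}\label{eq:coop}
\begin{aligned}
&y^c_{ij}\mapsto y^c_{q(i)q(j)},&&\theta^c_{ij}\mapsto\theta^c_{q(i)q(j)}
&&\text{if }\{i,j\}\not\subset A',\\
&y^c_{ij}\mapsto y'^{\,c}_{ij},&&\theta^c_{ij}\mapsto
\begin{cases}\theta'^{\,c}_{ij}+d\ell_a&(c\text{ complex})\\
\theta'^{\,c}_{ij}&(c\text{ real})\end{cases}\quad
&&\text{if }\{i,j\}\subset A',\\
&\ell_i\mapsto\ell_i\quad(i\notin A'),\quad&&\ell_i\mapsto\ell_a+\ell'_i\quad(i\in A').
\end{aligned}
\end{equation}

\begin{prop}\label{P:coop}
These formulas make $\hL$ a cooperad of CDGAs. Setting every $\ell_i$ and $d\ell_i$ to
zero makes $\cL$ a weight-graded cooperad of CDGAs, and the quotient map $\hL\to\cL$ is a
quasi-isomorphism of cooperads.
\end{prop}

\begin{proof}
We first check that \eqref{eq:coop} respects \eqref{eq:relations}. Only the three-term
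relation needs comment. If at most one of $i,j,k$ lies in $A'$, it is simply relabeled. If
$i,j\in A'$ and $k\notin A'$, its left side becomes
\[
\vartheta\,\theta_{ak}+\theta_{ak}\theta_{ka}+\theta_{ka}\,\vartheta ,
\]
where $\vartheta$ is the image of $\theta_{ij}$. The outer terms cancel, and the middle
one is $0$ or $-1$ as required. If all three indices lie in $A'$, the terms containing
$d\ell_a$ cancel.

So \eqref{eq:coop} defines a CDGA map on the ambient algebra
$\Apl(\Pi)\otimes O(A'')\otimes\BQ[\ell,d\ell]$. It sends $\cL(\{i,j\})$ into
$\cL(\{q(i),q(j)\})$ or into $\BQ[d\ell_a]\otimes\cL(\{i,j\})$, because the substitution
introduces no new $\theta^c$ on any face. By Lemma~\ref{L:Gamma}(ii) it maps $\hL(A'')$
into $\hL(A)\otimes\hL(A')$.

Consider an iterated cocomposition along a rooted tree. It sends $y^c_{ij}$ and
$\theta^c_{ij}$ to the corresponding generators at the vertex where the paths from $i$ and
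$j$ to the root meet. For complex $c$ it adds to the latter the sum of the $d\ell_e$ over
the edges $e$ from that vertex to the root. It sends $\ell_i$ to the sum of the $\ell_e$
along the path from $i$ to the root. This description does not depend on the order of the
cocompositions, which proves coassociativity. Equivariance is clear, and the counit is
$\ell\mapsto0$. The statements about $\cL$ follow, since $\BQ[\ell,d\ell]\to\BQ$ is a
quasi-isomorphism.
\end{proof}

\begin{remark}\label{R:natural}
Suppose that $W\subset V$ is the sum of some of the $V_c$. Use the same $\chi$ and the same
$w_c$ for $W$. The product of simplices for $W$ is a face $F$ of $\Pi$, and $O_F$ is the
algebra $O(A)$ for $W$. Restriction to this face gives morphisms of cooperads
$\hL_V\to\hL_W$ and $\cL_V\to\cL_W$, and the second preserves weights. By \eqref{eq:near},
$\psi$ carries this restriction to the restriction of forms to $\Conf_A(W)$.
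\end{remark}

\section{The operad of shrinking disks}\label{sec:P}

In this section we define a simplicial operad $\cP$ equivalent to $\cB_V$, on which the
forms of $\hL$ are compatible with composition.

\subsection{Asymptotic forms}
Let $\lambda$ be the coordinate on $[0,\infty)$. A smooth function on
$[0,\infty)\times\Delta^k$ is \emph{moderate} if each of its partial derivatives, of any
order $\geq0$, is uniformly $O((1+\lambda)^n)$ for some $n$. It is \emph{negligible} if each
is uniformly $O(e^{-b\lambda})$ for some $b>0$. The constants may depend on the derivative.
For vector-valued functions and for forms we apply these terms to the coefficients. We write
$f\equiv g$ when $f-g$ is negligible.

The negligible functions are an ideal in the ring of moderate functions. The chain rule gives
two further rules.
\begin{enumerate}
\item[(R1)] Let $g$ be a smooth compactly supported function on a vector space, and let
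$f_0,f_1$ be moderate maps to that space. Then $g(f_0)$ is moderate. If $f_0\equiv f_1$ then
$g(f_0)\equiv g(f_1)$, because
$g(f_1)-g(f_0)=(f_1-f_0)\cdot\int_0^1\nabla g(f_0+t(f_1-f_0))\,dt$.
\item[(R2)] Let $f$ be real and moderate. If $e^f$ is bounded then it is moderate, and if
$e^f=O(e^{-b\lambda})$ with $b>0$ then it is negligible.
\end{enumerate}

Let $\cG_k$ be the CDGA of moderate $\lambda$-dependent complex forms on $\Delta^k$, modulo
the negligible ones. Here $\lambda$ is only a parameter, so $d\lambda$ does not occur. The
$\cG_k$ form a simplicial CDGA over
\[
\Lambda:=\cG_0 .
\]
This is a nonzero $\BC$-algebra, since $1$ is not negligible. For a simplicial set $K$ put
$\cG(K)=\Hom(K,\cG_\bullet)$.

\begin{lemma}\label{L:deRham}
Integration over simplices is a quasi-isomorphism from $\cG(K)$ to the cochains
$C^*(K;\Lambda)$. If $K$ has finite Betti numbers, then $\Apl(K)\otimes\Lambda\to\cG(K)$ is a
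quasi-isomorphism.
\end{lemma}

\begin{proof}
A simplicial cochain complex is called \emph{extendable} if, in each degree, every
compatible family of elements on $\partial\Delta^k$ extends to $\Delta^k$. By
\cite[Proposition 10.5]{FHT}, a map of extendable simplicial cochain complexes that is a
quasi-isomorphism on each simplex is a quasi-isomorphism on every $K$. The complexes
$C^*(\Delta^\bullet;\Lambda)$ are extendable. So is $\cG_\bullet$: multiplication by the
simplicial maps $\Delta^k\to[0,1]$ contracts each simplicial vector space $\cG^n_\bullet$,
which is thus a contractible Kan complex.

The homotopy operator of the Poincar\'e lemma preserves moderate forms and negligible forms,
so $\Ho(\cG_k)=\Lambda$. This proves the first claim. The second follows by comparison with
the same statement for $\Apl(K)\to C^*(K;\BQ)$.
\end{proof}

\subsection{Shrinking disks}
For a configuration of disks and $i\neq j$ we use polar coordinates
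\[
p_j-p_i=e^{\rho_{ij}}\nu_{ij},\qquad\rho_{ij}\in\BR,\quad|\nu_{ij}|=1 .
\]

\begin{defin}
A $k$-simplex of $\cP(A)=\cP_V(A)$ is a map
$x=(p,r)\colon[0,\infty)\times\Delta^k\to\cB_V(A)$ with smooth coordinates such that
\begin{enumerate}
\item[(a)] all $p_i$, $\log r_i$, $\rho_{ij}$ and $\nu_{ij}$ are moderate;
\item[(b)] there is $b>0$ such that $r_ie^{-\rho_{ij}}=O(e^{-b\lambda})$ for all $i\neq j$.
\end{enumerate}
\end{defin}

\begin{lemma}\label{L:compose}
Pointwise composition makes $\cP$ a simplicial operad. For $x''=x\circ_ax'$ we have
\begin{equation}\label{eq:polar}
\begin{aligned}
&\rho''_{ij}\equiv\rho_{q(i)q(j)},&&\nu''_{ij}\equiv\nu_{q(i)q(j)}\quad
&&\text{if }\{i,j\}\not\subset A',\\
&\rho''_{ij}=\log r_a+\rho'_{ij},\quad&&\nu''_{ij}=\nu'_{ij}
&&\text{if }\{i,j\}\subset A'.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The second line is immediate, and so is the first if neither index is in $A'$. For $i\in A'$
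and $j\notin A'$,
\[
p''_j-p''_i=e^{\rho_{aj}}(\nu_{aj}-\eta),\qquad\eta=r_ae^{-\rho_{aj}}p'_i .
\]
By (a), (b) and (R2), $\eta$ is negligible. The vector $\nu_{aj}-\eta$ never vanishes, and its
length tends uniformly to $1$, so it stays in a compact subset of $V\setminus\{0\}$. Now (R1),
applied to cutoffs of $\log|v|$ and $v/|v|$, gives the first line.

Condition (a) for $x''$ follows from \eqref{eq:polar}, from $\log r''_i=\log r_a+\log r'_i$,
and from $p''_i=p_a+r_ap'_i$, where $r_a$ is moderate by (R2). In (b), the ratio is unchanged
for pairs in $A'$. For the other pairs, $r''_i\leq r_{q(i)}$ and
$\rho''_{ij}-\rho_{q(i)q(j)}$ is bounded. Finally, the constant identity disk lies in
$\cP(\{i\})$, and $\cP(\emptyset)$ is a point.
\end{proof}

Let $D$ be the open unit ball of $V$, and let $K(A)$ be the simplicial set of smooth simplices
of $\Conf_A(D)$. Choose a smooth function $r_0>0$ on $\Conf_A(D)$ so small that
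$(p_i,r_0(p))_{i\in A}$ always lies in $\cB_V(A)$. Define
\[
\sigma\colon K(A)\longrightarrow\cP(A),\qquad
\sigma(p)=\big(p_i,\,e^{-\lambda}r_0(p)\big)_{i\in A}.
\]

\begin{lemma}\label{L:equiv}
The map $\sigma$ is a homotopy equivalence. Evaluation at $\lambda=0$ is a morphism of operads
from $\cP$ to the singular complex of $\cB_V$, and it induces isomorphisms in homology.
\end{lemma}

\begin{proof}
Taking centers at $\lambda=0$ is a left inverse $\gamma$ of $\sigma$. For $x\in\cP(A)_k$ and
$t\in[0,1]$ put
\[
x_t(\lambda,\xi)=\big(p_i(t\lambda,\xi),\ e^{-(1-t)\lambda}\,r_i(t\lambda,\xi)\big)_{i\in A},
\qquad\xi\in\Delta^k .
\]
Condition (a) holds with $t$ as an additional variable. The ratios in (b) are
$O(e^{-bt\lambda-(1-t)\lambda})=O(e^{-\min(b,1)\lambda})$. Substituting simplicial maps
$\Delta^k\to[0,1]$ for $t$ thus gives a simplicial homotopy from the identity to
$x\mapsto x_0$. For fixed centers the allowed radii form a convex set, so linear interpolation
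from $r_i(0,\xi)$ to $r_0(p(0,\xi))$ continues this homotopy to $\sigma\gamma$.

The same interpolation shows that the center map $\cB_V(A)\to\Conf_A(D)$ is a homotopy
equivalence. Its composite with evaluation at $\lambda=0$ is $\gamma$, followed by the
inclusion of smooth simplices in continuous ones. Both of these are homology isomorphisms.
\end{proof}

\subsection{Evaluating logarithmic forms on shrinking disks}
For a $k$-simplex $x=(p,r)$ of $\cP(A)$ define a CDGA map
\[
\Theta_x\colon\hL(A)\longrightarrow\cG_k,\qquad
\Theta_x(\beta)=p^*\psi(\beta)\quad(\beta\in\cL(A)),\qquad\Theta_x(\ell_i)=\log r_i .
\]
The pullback is taken for each fixed $\lambda$. Let $\langle\hL\rangle$ be the simplicial operad
with $\langle\hL\rangle(A)_k=\Hom_{\CDGA}(\hL(A),\cG_k)$. Its composition is given by
cocomposing in $\hL$ and then multiplying in $\cG_k$.

\begin{prop}\label{P:Theta}
The maps $\Theta_x$ are well defined, and $x\mapsto\Theta_x$ is a morphism of simplicial operads
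$\cP\to\langle\hL\rangle$. The adjoint maps
\[
\Theta\colon\hL(A)\otimes\Lambda\longrightarrow\cG(\cP(A))
\]
are quasi-isomorphisms.
\end{prop}

\begin{proof}
Let $\beta\in\cL(\{i,j\})$. In the polar coordinates $(\rho,\nu)$ of $p_j-p_i$, the function
$\varphi_{ij}$ and the real $\theta^c_{ij}$ depend only on $\nu$. For complex $c$,
\begin{equation}\label{eq:dlog}
\theta^c_{ij}=d\rho+d\log\nu^c .
\end{equation}
Hence
\begin{equation}\label{eq:shape}
\psi(\beta)=\nu^*\alpha_0+d\rho\wedge\nu^*\alpha_1
\end{equation}
for some smooth forms $\alpha_0,\alpha_1$ on the unit sphere. Extend them to compactly supported
forms on $V$. By (R1), $p^*\psi(\beta)$ is moderate, and its class in $\cG_k$ depends only on
$\rho_{ij}$ and $\nu_{ij}$ modulo negligible functions. By Lemma~\ref{L:Gamma}(ii), $\Theta_x$ is
well defined. It is clearly compatible with simplicial operators, relabelings and the unit.

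We must show that $\Theta_{x\circ_ax'}$ equals the cocomposition \eqref{eq:coop} followed by
$\Theta_x\cdot\Theta_{x'}$. Both are CDGA maps, so it suffices to compare them on the $\ell_i$ and
on the algebras $\cL(\{i,j\})$. On the $\ell_i$ they agree because radii multiply. For
$\{i,j\}\not\subset A'$ they agree by \eqref{eq:shape} and the first line of \eqref{eq:polar}. For
$\{i,j\}\subset A'$, the second line of \eqref{eq:polar} leaves $\nu$ unchanged and adds
$d\log r_a$ to $d\rho$. By \eqref{eq:dlog} this is precisely the substitution
$\theta^c_{ij}\mapsto\theta'^{\,c}_{ij}+d\ell_a$ for complex $c$.

For the last statement, consider the composite
\[
\cL(A)\otimes\Lambda\longrightarrow\hL(A)\otimes\Lambda\xrightarrow{\ \Theta\ }\cG(\cP(A))
\xrightarrow{\ \sigma^*\ }\cG(K(A))\xrightarrow{\ \int\ }C^*(K(A);\Lambda).
\]
The three maps other than $\Theta$ are quasi-isomorphisms, the last two by Lemmas~\ref{L:deRham}
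and~\ref{L:equiv}. The centers of $\sigma(p)$ do not depend on $\lambda$. So the composite is
$\psi$ followed by the ordinary de Rham map of $\Conf_A(D)$, with scalars extended from $\BC$ to
$\Lambda$. It is a quasi-isomorphism by Proposition~\ref{P:psi}, since
$\Conf_A(D)\subset\Conf_A(V)$ is a homotopy equivalence of spaces with finite Betti numbers.
\end{proof}

In the situation of Remark~\ref{R:natural}, $\cP_W$ is a suboperad of $\cP_V$. For $x$ in $\cP_W$,
the map $\Theta_x$ for $V$ is the restriction $\hL_V\to\hL_W$ followed by the map $\Theta_x$ for
$W$. Thus $\Theta$ is natural for the inclusion $W\subset V$.

\section{Proofs of the formality theorems}\label{sec:proofs}

We first choose the decompositions and the weights. For Theorems~\ref{T:stable}
and~\ref{T:unstable}, take $V=\BR$ if $N=1$. If $N\geq2$, take $V=\BC\oplus\BR^{N-2}$, split the
second summand into lines, and give the complex summand weight $N-1$.

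For Theorem~\ref{T:relative}, let $W\subset V$ be the image of the isometry, and decompose the
$m$-dimensional space $W$ in the way just described. Since $N-m\geq2$, we can write
\[
V=W\oplus\BC\oplus\BR^{N-m-2}.
\]
Give the new complex summand weight $N-m$. Then \eqref{eq:weights} holds for both $W$ and $V$, so
$\cL_V\to\cL_W$ is a weight-preserving morphism of pure cooperads. This is the only place where the
codimension matters.

Below, $\cB$, $\cP$, $\hL$ and $\cL$ denote the operads and cooperads attached to $V$ or, in the
relative case, the morphisms attached to $W\subset V$.

\begin{proof}[Proof of Theorem~\ref{T:unstable} and of the unstable part of Theorem~\ref{T:relative}]
Regard all four as functors on $\cT$. We have $\langle\hL\rangle(X)_k=\Hom_{\CDGA}(\hL(X),\cG_k)$ for
every $X\in\cT$, because $\otimes$ is the coproduct of CDGAs. So Proposition~\ref{P:Theta} gives the
middle arrow of the following zig-zag, which is natural in $X$:
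\[
\Apl(\cB(X))\otimes\Lambda\longrightarrow\cG(\cP(X))\xleftarrow{\ \Theta\ }
\hL(X)\otimes\Lambda\longrightarrow\cL(X)\otimes\Lambda .
\]
The first arrow comes from evaluation at $\lambda=0$. It is a quasi-isomorphism by
Lemmas~\ref{L:deRham} and~\ref{L:equiv}. The other two are quasi-isomorphisms by
Propositions~\ref{P:Theta} and~\ref{P:coop} and the K\"unneth formula. The functor
$X\mapsto\cL(X)\otimes\Lambda$ is pure by Proposition~\ref{P:purity} and the K\"unneth formula. By
Proposition~\ref{P:descent}, the functor $X\mapsto\Apl(\cB(X))$ is formal over $\BQ$. Now apply
Lemma~\ref{L:diagram}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:stable} and of the stable part of Theorem~\ref{T:relative}]
The duals $\Hom_\BQ(\hL,\Lambda)$ and $\Hom_\BQ(\cL,\Lambda)$ are operads of chain complexes over
$\Lambda$, or morphisms of such. With the usual Koszul signs, define a map on the simplicial chains of
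$\cP$ by
\[
I\colon C_*(\cP;\Lambda)\longrightarrow\Hom_\BQ(\hL,\Lambda),\qquad
I(x)(\beta)=\int_{\Delta^k}\Theta_x(\beta)\quad\text{for }x\in\cP(A)_k .
\]
It is a chain map by Stokes' formula, and it respects units and relabelings.

Let $x\in\cP(A)_k$ and $x'\in\cP(A')_l$, and let $\sum\beta_1\otimes\beta_2$ be the cocomposition of
$\beta\in\hL(A'')$. The composite of the chains $x$ and $x'$ is the signed sum of the simplices in the
shuffle triangulation of $\Delta^k\times\Delta^l$. By Proposition~\ref{P:Theta}, on each of these
simplices $\Theta(\beta)$ is the restriction of
\[
\sum\mathrm{pr}_1^*\Theta_x(\beta_1)\wedge\mathrm{pr}_2^*\Theta_{x'}(\beta_2).
\]
Fubini's theorem then shows that $I$ is a morphism of operads. In homology, $I$ is the $\Lambda$-linear
dual of the isomorphism $\Ho(\hL(A))\otimes\Lambda\to\Ho^*(\cP(A);\Lambda)$ given by
Proposition~\ref{P:Theta} and Lemma~\ref{L:deRham}. These are free modules of finite rank, so $I$ is a
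quasi-isomorphism.

We obtain a zig-zag of quasi-isomorphisms
\[
\Sing_*(\cB;\BQ)\otimes\Lambda\longleftarrow C_*(\cP;\Lambda)\xrightarrow{\ I\ }
\Hom_\BQ(\hL,\Lambda)\longleftarrow\Hom_\BQ(\cL,\Lambda).
\]
Each $\cL(A)$ has finitely many weights, so the last term is the direct sum of the complexes
$\Hom_\BQ(\cL_w,\Lambda)$. Giving these weight $-w$ makes it pure, by Proposition~\ref{P:purity}.
Proposition~\ref{P:descent} shows that $\Sing_*(\cB;\BQ)$ is formal over $\BQ$.
\end{proof}

\end{document}
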